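\documentclass[11pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Hloc}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\dn}{\mathfrak d}
\newcommand{\dirac}{\boldsymbol\delta}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{Linear-Scaling Approximation of Coulombic Ground-State Energies by Neural Jastrow--Slater Wave Functions}
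\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how the cost of the electronic ground-state problem grows with the number $N$ of electrons. Let $E$ be the fermionic ground-state energy of the continuum Coulomb Hamiltonian of a neutral molecule whose clamped point nuclei have bounded charges and mutual distances bounded from below. For every $\eps>0$, we prove that a single Slater determinant multiplied by a neural Jastrow factor, with at most $KN$ parameters in total, has energy at most
\[
E+\eps N .
\]
A randomized classical algorithm finds such a wave function, and computes $E$ up to $\eps N$, in $KN$ operations up to logarithmic factors. The constant $K=\exp(C\eps^{-c})$ depends neither on $N$ nor on the geometry of the molecule. No spectral gap, periodicity or weak-correlation hypothesis is made. The proof replaces the many-body problem by a finite, explicitly computable density functional and shows that every block-local minimum of this functional is almost global.
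\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Consider $L$ clamped nuclei with charges $Z^1,\dots,Z^L$ and positions $R^1,\dots,R^L\in\R^3$. The energy of $n$ electrons in their field is given by
\begin{equation}\label{eq:H}
H_n=-\sum_{i=1}^n\Delta_{x^i}-\sum_{i=1}^n\sum_{\ell=1}^L\frac{Z^\ell}{|x^i-R^\ell|}
+\sum_{i<j}\frac1{|x^i-x^j|}+U,
\qquad U=\sum_{\ell<\ell'}\frac{Z^\ell Z^{\ell'}}{|R^\ell-R^{\ell'}|},
\end{equation}
which acts on antisymmetric functions of positions and spins. We are interested in the neutral molecule, so we set $N=\sum_\ell Z^\ell$ and $E=\inf\operatorname{spec}H_N$.

Standard discretizations of $H_N$ have dimension exponential in $N$. Neural-network wave functions \cite{Pfau,Hermann} are designed to avoid this growth, and the study of Coulombic eigenfunctions in Barron spaces aims to explain why they can. A regularity theorem provides a convergence rate that does not depend on the dimension. The dependence on $N$, however, remains in the norm of the eigenfunction. Two questions are therefore left open. Is a number of parameters polynomial in $N$ sufficient? If so, can these parameters be found in polynomial time?

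We answer both questions positively when accuracy is measured per electron. For nuclei of bounded charge that keep a minimal distance from each other, we construct a wave function
\begin{equation}\label{eq:ansatz}
\Psi(\mathbf x^1,\dots,\mathbf x^N)
=g\Bigl(\sum_{i=1}^Nf(\mathbf x^i)\Bigr)\,\det\bigl[\varphi_k(\mathbf x^i)\bigr]_{i,k=1}^N ,
\end{equation}
where $f,g,\varphi_k$ are neural networks of total size $O_\eps(N)$, such that
\[
E\le\frac{\ang{\Psi,H_N\Psi}}{\ang{\Psi,\Psi}}\le E+\eps N .
\]
The construction is an algorithm whose cost is linear in $N$ up to logarithms. The precise statement is Theorem~\ref{thm:main}.

\subsection{State of the art}

Barron's theorem \cite{Barron} turns Fourier integrability into dimension-independent approximation rates. Yserentant \cite{Yserentant2026} showed that electronic eigenfunctions have spectral Barron regularity of every order $s<1$. Ehrlacher \cite{Ehrlacher}, whose work is our starting point, reached every $s<2$ after division by a cut-off Jastrow factor. Ming and Yu \cite{MingYu} obtained this range independently and proved that it is optimal among universal factors. Mixed regularity likewise gives rates with exponents independent of $N$ \cite{Yserentant2010,GriebelHamaekers}. None of these results bounds the cost by a polynomial in $N$.

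Concerning the ansatz, Carleo and Rossi \cite{CarleoRossi} proved that one fixed determinant, multiplied by a symmetric function, approximates every fermionic wave function in $H^1$. Lemma~\ref{lem:network} below is a quantitative form of that fact for finite element functions. Its cost is exponential in the number of electrons, and we only apply it to groups of bounded size.

Linear scaling is a long-standing goal, associated with Kohn's principle of nearsightedness \cite{Kohn}. Its standard justification concerns one-body models with a gap or at positive temperature \cite{Benzi}. For the many-body problem, efficient quantum algorithms are known under additional hypotheses such as weak correlation \cite{Leimkuhler}. In the other direction, electronic problems are QMA-hard at high accuracy \cite{SchuchVerstraete}. According to the recent preprint \cite{OpenAI}, this holds for the continuum problem with unit point charges and a total error of order one.

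Approximation schemes with extensive error are known for spin Hamiltonians on planar or dense graphs \cite{BBT,BrandaoHarrow}. Constant approximation ratios are known for finitely many fermionic modes with density--density interactions \cite{Stroeks}. On a lattice with short-range forces one can simply cut the system into boxes. This fails for \eqref{eq:H}. The interaction is not summable, and losing a fraction $\eps$ of the electrons can change the energy by $\eps^2N^{5/3}$. Distant boxes can exchange charge. Moreover, there is no a priori limit on the number of electrons in a box or on the region they occupy.

The closest analytic work concerns thermodynamic limits and the local density approximation. From it we take the tetrahedral inequality of Graf and Schenker \cite{GrafSchenker}, localization in Fock space \cite{HLS,Lewin}, and the idea of Lewin, Lieb and Seiringer \cite{LLS} of applying that inequality to the charge fluctuation. Our trial states are products of group functions in the sense of McWeeny \cite{McWeeny}, and our functional is a penalized local version of Lieb's \cite{Lieb}. Comparing a local optimum with a global one piece by piece is a method from computational geometry \cite{ChanHarPeled,MustafaRay}. To our knowledge, no polynomial bound in $N$, on either the size or the cost, was known for \eqref{eq:H} with general geometry and arbitrarily small error per electron.

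\subsection{Contributions}

\begin{enumerate}
\item We prove that $E$ agrees, up to $\eps N$, with the minimum of a density functional on a finite set. The functional consists of a Hartree term, a penalty on the total charge, and $O_\eps(N)$ local terms, each computable at a cost independent of $N$.
\item We prove that a density which cannot be improved in any ball of a fixed radius is almost a global minimizer. As a consequence, random block descent converges in $O_\eps(N\log N)$ steps.
\item We convert every almost minimizing density into a wave function \eqref{eq:ansatz} with exactly $N$ electrons, size $O_\eps(N)$ and energy at most $E+\eps N$.
\end{enumerate}

\section{Preliminaries}

Section~\ref{sec:setting} describes the molecules, the ansatz and the cost model. Sections~\ref{sec:norms} and~\ref{sec:tilings} collect the electrostatic tools.

\subsection{Molecules, states and networks}\label{sec:setting}

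Fix $Z\ge1$ and $0<d\le1$. A molecule is \emph{admissible} if its charges are integers in $[1,Z]$ and $|R^\ell-R^{\ell'}|\ge d$ for $\ell\neq\ell'$. With $\dirac_x$ denoting a Dirac mass, we put
\[
\nu=\sum_\ell Z^\ell\dirac_{R^\ell},\qquad
\dn(x)=\min_\ell|x-R^\ell|,\qquad D=2+\max_\ell|R^\ell| .
\]
Constants $C$ depend only on $Z$ and $d$, and exponents $c$ are absolute. Both may vary from line to line.

A \emph{wave function} with $n$ electrons is a non-zero antisymmetric $H^1$ function of $\mathbf x^1,\dots,\mathbf x^n\in\R^3\times\{\pm1\}$. The case $n=0$ is the vacuum. Its energy $\En(\psi)$ is the Rayleigh quotient of $H_n$, and $T=-\sum_i\Delta_{x^i}$. A \emph{state} $\Gamma$ is a probability mixture of normalized wave functions, with bounded electron number and finite mean kinetic energy. We identify it with a density matrix on Fock space and write $\ang\cdot_\Gamma$ for expectations. It defines a random configuration $X=\sum_i\dirac_{x^i}$ and a density $\rho_\Gamma=\E X$.

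We use two standard constructions. First, suppose that finitely many normalized wave functions have their electrons in pairwise disjoint compact sets. The kinetic energy of their normalized wedge product is then the sum of their kinetic energies. Its configuration is the sum of their configurations, drawn independently.

Second, let $\Psi$ be a normalized $N$-electron wave function, and let $\chi_\alpha$ be Lipschitz functions with $\sum_\alpha\chi_\alpha^2=1$. The \emph{localized states} \cite{Lewin} are
\[
\Gamma_\alpha=\bigoplus_{n=0}^N\binom Nn\Tr_{n+1,\dots,N}|\Psi_{\alpha,n}\rangle\langle\Psi_{\alpha,n}|,
\qquad
\Psi_{\alpha,n}=\Psi\prod_{i\le n}\chi_\alpha(x^i)\prod_{i>n}\sqrt{1-\chi_\alpha^2(x^i)} .
\]
The configuration of $\Gamma_\alpha$ is obtained from that of $\Psi$ by keeping each electron independently with probability $\chi_\alpha^2(x^i)$. The IMS formula reads
\begin{equation}\label{eq:IMS}
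\sum_\alpha\ang T_{\Gamma_\alpha}=\ang T_\Psi+\int\rho_\Psi\sum_\alpha|\nabla\chi_\alpha|^2 .
\end{equation}

\begin{definition}[Neural Jastrow--Slater function]
A network is a finite sequence of units, each of which applies $t\mapsto t$, $t_+$ or $t_+^2$ to an affine combination of the inputs and of earlier units. Its size is the number of units and non-zero weights. Complex numbers are treated as pairs of reals. A neural Jastrow--Slater function, or NJS function, is a wave function of the form \eqref{eq:ansatz}, with any number of electrons, in which $f$ is a vector-valued network and $g,\varphi_k$ are complex-valued networks. Its size is their total size. It is carried by $O\subset\R^3$ if $f$ and the $\varphi_k$ vanish at positions outside $O$.
\end{definition}

Since $t^2=t_+^2+(-t)_+^2$, multiplication is performed exactly by a network of bounded size. The same holds for a tensor-product hat function.

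The \emph{cost} of an algorithm is its number of elementary operations. These are arithmetic operations, square roots and comparisons of real numbers, memory accesses, and draws of a uniform or Gaussian random number.

\begin{lemma}[Gluing and padding]\label{lem:glue}
(a) The wedge product of NJS functions carried by disjoint compact sets is an NJS function. Its size is at most $C$ times the sum of their sizes.

(b) If $\psi$ has $n\le N$ electrons, then $\En(\psi)\ge E$. If moreover $\psi$ is an NJS function carried by a given ball and $0<\delta\le1$, then gluing $N-n$ explicit hat functions to it yields an $N$-electron NJS function of energy at most $\En(\psi)+C\delta N$.
\end{lemma}

\begin{proof}
(a) Take the determinant of all the orbitals, concatenate the maps $f$, and multiply the factors $g$. The determinant vanishes unless each set contains its own number of electrons. In that case it is block diagonal up to a permutation, and each factor $g$ sees exactly its own electrons. The result is a constant multiple of the wedge product.

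(b) Use hat functions of width $1/\delta$, at distance at least $N/\delta$ from one another and from the ball. Each of them adds at most $C\delta^2+\delta$ to the energy. This estimate applies to any compactly supported $\psi$. Letting $\delta\to0$ and using density gives the first assertion.
\end{proof}

\subsection{Smeared Coulomb norms}\label{sec:norms}

Let $\phi$ be the probability density proportional to $\exp(-1/(1-4|x|^2))\one_{|x|<1/2}$, and let $\phi_a=a^{-3}\phi(\cdot/a)$. We split the Coulomb kernel as
\[
\frac1{|x|}=w_a(x)+u_a(x),\qquad w_a=\phi_a*\phi_a*|\cdot|^{-1}.
\]
The function $w_a$ is smooth, positive definite and superharmonic. Its maximum is $w_a(0)=\omega/a$, where $\omega=w_1(0)$. By Newton's theorem, the radial function $u_a$ satisfies
\begin{equation}\label{eq:ua}
0\le u_a(r)\le r^{-1}\one_{r<a},\qquad 0\le-u_a'(r)\le r^{-2}\one_{r<a}.
\end{equation}
For finite signed measures, we write $|\sigma|_1$ for the total variation and set
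\[
(\sigma,\sigma')_a=\iint w_a(x-x')\dd\sigma(x)\dd\sigma'(x'),\qquad
\|\sigma\|_a^2=(\sigma,\sigma)_a=\frac1{2\pi^2}\int\frac{|\widehat{\phi_a*\sigma}(\xi)|^2}{|\xi|^2}\dd\xi .
\]
We also set $\Pi(\sigma)=\sum_B|\sigma|(B)^2$, where $B$ runs over the unit lattice cubes.

Let $a\le d$, $v_a=u_a*\nu$ and $Y_a=\sum_{i<j}u_a(x^i-x^j)$. Expanding the square gives
\begin{equation}\label{eq:split}
H_n=T-\sum_iv_a(x^i)+Y_a+\frac12\|X-\nu\|_a^2-\frac\omega{2a}\Bigl(n+\sum_\ell(Z^\ell)^2\Bigr).
\end{equation}
Put $v^*(x)=Z\sum_\ell|x-R^\ell|^{-2}\one_{|x-R^\ell|<d}$. The balls in this sum have bounded overlap, so $v_a^2\le Cv^*$. Hardy's inequality, localized near each nucleus, gives uniformly in $a\le d$
\begin{equation}\label{eq:hardy}
v^*\le C(1-\Delta),\qquad \|v_a\varphi\|_{L^2}\le C\|\varphi\|_{H^1},\qquad v_a\le-\tfrac12\Delta+C .
\end{equation}

\begin{lemma}[Stability]\label{lem:stability}
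Every normalized wave function $\psi$ with $n$ electrons satisfies
\[
\bigl\langle T+Y_d+\Pi(X)+\|X-\nu\|_d^2\bigr\rangle_\psi\le C\bigl(\En(\psi)+C(N+n)\bigr).
\]
Furthermore $|E|\le CN$ and $U\le CN^{5/3}$.
\end{lemma}

\begin{proof}
We have $u_d(r)\ge1$ for $r\le1/C$. Subdividing the unit cubes into cubes of this diameter gives $\Pi(X)\le C(n+Y_d)$. The first inequality, and with it $E\ge-CN$, now follows from \eqref{eq:split} and \eqref{eq:hardy}.

For the upper bound on $E$, place $Z^\ell$ electrons in fixed radial orbitals with disjoint supports in $B(R^\ell,d/3)$. These neutral atoms do not interact, by Newton's theorem, and each has energy at most $C$. Finally, the $k$-th nearest neighbour of a nucleus is at distance at least $k^{1/3}/C$, which bounds $U$.
\end{proof}

\subsection{Random tilings}\label{sec:tilings}

The planes $x_i=x_j$ cut the unit cube into six congruent tetrahedra. We extend this pattern periodically, translate it by a uniform vector in $[0,1]^3$, apply a uniform rotation, and dilate by $\lambda\ge1$. The result is the \emph{random tiling of scale $\lambda$}, denoted by $\mathcal T$. Its elements are called cells, and boundary points are assigned to one adjacent cell. A given point is within distance $r$ of a face with probability at most $Cr/\lambda$.

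The next lemma is the inequality of Graf and Schenker \cite{GrafSchenker}, adapted to $w_a$. A proof is included in the appendix.

\begin{lemma}[Tetrahedral decoupling]\label{lem:GS}
For $0<a\le1$ and every finite signed measure $\sigma$,
\[
\E_{\mathcal T}\sum_{Q\in\mathcal T}\|\one_Q\sigma\|_a^2\le\|\sigma\|_a^2+\frac C\lambda\,\Pi(\sigma).
\]
\end{lemma}

\begin{lemma}[Moving charge]\label{lem:transport}
Let $0<a\le1$.

(a) If $\sigma'$ is obtained from $\sigma\ge0$ by moving mass over distances at most $\kappa\le1$, then $\|\sigma'-\sigma\|_a^2\le Ca^{-3}\kappa^2\Pi(\sigma)$.

(b) For each cell $Q$, let $\sigma_Q$ be a measure on $Q$ of total mass zero, whose negative part can be transported to its positive part at cost (mass times distance) at most $t_Q$. Then
\[
\Bigl\|\sum_Q\sigma_Q\Bigr\|_a^2+\sum_Q\|\sigma_Q\|_a^2\le Ca^{-3}\sum_Qt_Q^2 .
\]
One can always take $t_Q=C\lambda|\sigma_Q|_1$.
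\end{lemma}

\begin{proof}
The measure $\dirac_x-\dirac_{x'}$ is the divergence of a vector measure of mass $|x-x'|$ on the segment $[x,x']$. For a finite vector measure $p$, Plancherel's theorem gives
\[
\|\operatorname{div}p\|_a^2\le4\pi\|\phi_a*p\|_{L^2}^2\le Ca^{-3}\Pi(p).
\]
Superposing segments proves (a). It also proves (b), since cells are convex and a unit cube meets at most $C$ of them.
\end{proof}

\section{Systems with a bounded number of electrons}\label{sec:small}

This section contains the estimates that may be exponential in the number of electrons. For $0<h\le1$ and $y\in h\Z^3$, let $b_y(x)=\prod_{j=1}^3(1-|x_j-y_j|/h)_+$. A \emph{finite element space} $\mathcal V$ is spanned by finitely many $b_y$, each taken with both spins.

\subsection{Finite elements}

\begin{lemma}[Discretization]\label{lem:FE}
Let $\psi$ be a normalized wave function with $n\ge1$ electrons in a bounded set $O$. Let $\mathcal V$ be spanned by the hat functions supported within distance $3h$ of $O$. There is $\psi_h\in\bigwedge^n\mathcal V$ with
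\[
\|\psi_h\|_{L^2}\le1,\qquad\|\nabla\psi_h\|_{L^2}\le\|\nabla\psi\|_{L^2},\qquad
\|\psi-\psi_h\|_{L^2}\le Cnh\|\nabla\psi\|_{L^2}.
\]
Consequently $|\rho_\psi-\rho_{\psi_h}|_1\le Cn^2h\|\psi\|_{H^1}$. If $W$ is a real potential with $\|W\varphi\|_{L^2}\le\kappa\|\varphi\|_{H^1}$ for all $\varphi$, then
\[
\ang{\psi_h,(T+W)\psi_h}\le\ang{\psi,(T+W)\psi}+C\kappa nh\|\psi\|_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
For a function $\varphi$ of one variable, let $I\varphi$ be the piecewise linear function whose value at $kh$ is the mean of $\varphi$ on $[kh-h/2,kh+h/2]$. On $(kh,kh+h)$, its derivative is the mean of $\varphi'$ weighted by the hat function centred at $kh+h/2$. Translates of a hat function by $h\Z$ sum to one. Jensen's inequality therefore shows that $I$ increases neither $\|\varphi\|_{L^2}$ nor $\|\varphi'\|_{L^2}$. By Poincar\'e's inequality, $\|\varphi-I\varphi\|_{L^2}\le Ch\|\varphi'\|_{L^2}$.

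Apply $I$ in all $3n$ variables to obtain $\psi_h$. This preserves antisymmetry and gives the first three bounds. The densities differ by at most $2n\|\psi-\psi_h\|_{L^2}$. The potential energies differ by at most $\|\psi-\psi_h\|_{L^2}(\|W\psi\|_{L^2}+\|W\psi_h\|_{L^2})$.
\end{proof}

\subsection{Reduction to one determinant}

The zero set of a complex Vandermonde determinant has codimension two, so it can be cut out at a small cost in $H^1$. This gives the following version of the density theorem of \cite{CarleoRossi}.

\begin{lemma}[One determinant]\label{lem:network}
Let $\mathcal V$ be a finite element space of dimension $J$, and let $\Omega$ be the union of the supports of its elements. Let $\psi\in\bigwedge^n\mathcal V$ be normalized, with $n\ge1$, and let $0<\gamma<1$. There is an NJS function $\widetilde\psi$ with $\|\widetilde\psi-\psi\|_{H^1}\le\gamma$, whose electrons lie in $\Omega$ and which is carried by the $2h$-neighbourhood of $\Omega$. Its size, and the cost of writing it down, are at most $(CJ)^{cn}(h\gamma)^{-2}$.
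\end{lemma}

\begin{proof}
Let $p(k)\in\{0,1\}$ be the parity of $k$. Summing over the grid points $y$ of the closed set $\Omega$, define
\[
z=\frac12\sum_y\bigl(p(y_1/h)+\mathrm i\,p(y_2/h)\bigr)b_y,\qquad
\varphi_k=z^{k-1}\sum_yb_y,\qquad S=\det[\varphi_k(x^i)]_{i,k=1}^n .
\]
On each grid cube of $\Omega$, the map $z$ is affine and sends the uniform distribution to the uniform distribution on a square of side $1/2$. On $\Omega^n$ we have
\[
\tau:=|S|^2=\prod_{i<j}r_{ij}^2,\qquad r_{ij}=|z(x^i)-z(x^j)|\le1 .
\]
For an integer $m\ge1$, set
\[
\Theta(\tau)=\frac1m\sum_{k=1}^m\bigl(1-(1-\tau)^{2^k}\bigr),\qquad\widetilde\psi=\Theta(\tau)\,\psi .
\]

\medskip\noindent{\bfseries Step 1: representation.} We have
\[
\widetilde\psi=S\cdot\psi\overline S\cdot\frac1m\sum_{k=1}^m\prod_{j=0}^{k-1}\bigl(1+(1-\tau)^{2^j}\bigr).
\]
The last factor is computed from $\tau$ with $O(m)$ additions and multiplications. For any orbitals $\xi_1,\dots,\xi_n$,
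\[
\det[\xi_j(\mathbf x^i)]\;\overline S=\det\Bigl[\sum_i\xi_j(\mathbf x^i)\overline{\varphi_k(x^i)}\Bigr]_{j,k}.
\]
Let $f$ list the products $\xi\overline{\varphi_k}$, where $\xi$ is a basis function of $\mathcal V$ or one of the $\varphi_j$. Then $\psi\overline S$ and $\tau$ are polynomials in $\sum_if(\mathbf x^i)$, of degree $n$ and with at most $J^n$ terms. So $\widetilde\psi$ has the form \eqref{eq:ansatz}, with size at most $(CJ)^{cn}+Cm$.

\medskip\noindent{\bfseries Step 2: error.} For $0<\tau\le1$, the inequality $1-\tau\le e^{-\tau}$ gives
\[
0\le1-\Theta(\tau)\le\frac Cm\Bigl(1+\log\frac1\tau\Bigr),\qquad
0\le\tau\Theta'(\tau)\le\frac Cm\min(1,2^m\tau).
\]
Since $\tau\le r_{ij}^2$ and $|\nabla\tau|\le Ch^{-1}\tau\sum r_{ij}^{-1}$, it follows that on $\Omega^n$
\[
|\nabla[\Theta(\tau)]|\le\frac C{hm}\sum_{i<j}\frac{\min(1,2^mr_{ij}^2)}{r_{ij}} .
\]
Now $\int_0^1\min(1,2^mr^2)^2r^{-1}\dd r\le Cm$. The mean of $|1-\Theta(\tau)|^2+h^2|\nabla[\Theta(\tau)]|^2$ over $\Omega^n$ is therefore at most $Cn^4/m$. The function $\psi$ is multilinear on grid cubes and $|\Omega|\le CJh^3$, so
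\[
|\Omega|^n\bigl(\|\psi\|_{L^\infty}^2+h^2\|\nabla\psi\|_{L^\infty}^2\bigr)\le(CJ)^n .
\]
Hence $\|\widetilde\psi-\psi\|_{H^1}^2\le(CJ)^nh^{-2}/m$. Take $m=\lceil(CJ)^n(h\gamma)^{-2}\rceil$.
\end{proof}

\begin{proposition}[Small molecules]\label{prop:small}
Let $0<\delta\le1$. For an admissible molecule one can compute $E$ up to $C\delta N$, together with an $N$-electron NJS function of energy at most $E+C\delta N$. The size is at most $\exp(C(N/\delta)^c)$, and the cost is at most $\exp(C(N/\delta)^c)\log^cD$.
\end{proposition}

\begin{proof}
Let $r=N/\delta$ and $\vartheta=\frac\pi2\min(1,(\dn/r-1)_+)$. Localize an $N$-electron wave function of energy at most $E+\delta$ with the pair $\cos\vartheta,\sin\vartheta$, and keep only the first localized state. The IMS error is at most $CN/r^2$. Each discarded electron has attraction energy at least $-N/r$, and the other discarded terms are non-negative. Some member $\psi$ of the remaining mixture therefore has $n\le N$ electrons, all in $\{\dn\le2r\}$, and satisfies $\En(\psi)\le E+C\delta N$. By Lemma~\ref{lem:stability}, $\|\psi\|_{H^1}^2\le CN$.

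Apply Lemma~\ref{lem:FE} with $O=\{\dn\le2r\}$, $h=\delta/(CN^4)$ and $W=H_n-T-\En(\psi)$. Hardy's inequality allows $\kappa=CN^2$. Together with Lemma~\ref{lem:glue}(b), this shows that the lowest Galerkin eigenvalue on $\bigoplus_{n\le N}\bigwedge^n\mathcal V$ lies in $[E,E+C\delta N]$. Here $\dim\mathcal V\le CN(r/h)^3$. Quadrature and linear algebra give this eigenvalue up to $\delta$, and a corresponding vector with a definite electron number, at the stated cost. We finish with Lemma~\ref{lem:network}, taking $\gamma=C^{-1}(\delta/N)^c$, and Lemma~\ref{lem:glue}(b).
\end{proof}

\section{A localization and descent argument for the many-body problem}

\begin{theorem}[Linear scaling]\label{thm:main}
There are an absolute constant $c$ and a constant $C=C(Z,d)$ with the following property. Let $0<\eps\le1$ and $K=\exp(C\eps^{-c})$.
\begin{enumerate}
\item For every admissible molecule there is an $N$-electron NJS function $\Psi$ of size at most $KN$ such that
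\[
E\le\En(\Psi)\le E+\eps N .
\]
\item There is a randomized algorithm which takes $\eps$ and the nuclear data as input and has cost at most $KN\log^c(ND)$. With probability at least $2/3$, it returns such a function $\Psi$ and a number $\widetilde E$ with $|\widetilde E-E|\le\eps N$.
\end{enumerate}
\end{theorem}

\begin{remark}[Scope]
The statement concerns the energy. It does not assert that $\Psi$ is close in $L^2$ to an eigenfunction. It gives no polynomial bound at fixed total error, and $K$ is far too large for practical use. The hardness result \cite{OpenAI} indicates that some restriction on the accuracy is needed, although its instances are not required to be admissible. Our Jastrow factor is complex-valued and may vanish. For large $N$ it is a product of cut-off factors, each depending on the electrons in a region of diameter $O(\eps^{-2})$.
\end{remark}

\paragraph{Proof strategy.}
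We first replace a near ground state by a product of mixed states on the cells of a random tiling. Next we use potential theory to bound the number of occupied cells and the number of electrons in each. Electrons removed in this step are retained as a classical charge, because deleting them would disturb the long-range field. This leads to a functional $\F$ of a discretized density. We then show that every value of $\F$ near its minimum is realized by a wave function, and that $\F$ can be minimized by local moves.

\paragraph{Parameters.}
Let $\delta\le d$ be the reciprocal of an integer, small enough in terms of $Z$ and $d$. We set
\[
\lambda=\delta^{-2},\quad A=\delta^{-c_1},\quad\eta=\delta^{c_2},\quad M=40\lambda\eta^{-2},\quad
h=\delta^{c_3},\quad\Lambda=\delta^{-c_4},\quad N_0=\delta^{-c_5}.
\]
The absolute integers $c_1,\dots,c_5$ are chosen in this order, each large enough given the previous ones. To keep track of this order we use three kinds of generic bounds.
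\begin{itemize}
\item $P$ stands for $C\delta^{-c}$, with $c$ independent of all the $c_j$.
\item $P_*$ stands for $C\delta^{-c}$, with $c$ depending only on $c_1,c_2,c_3$.
\item $K$ stands for $\exp(C\delta^{-c})$, with no restriction on the absolute exponent $c$.
\end{itemize}

\subsection{Product states}

Let $\mathcal T$ be the random tiling of scale $\lambda$. For a cell $Q$, let $Q_t=\{x\in Q:\dist(x,\partial Q)\ge t\}$. A \emph{product state} is a family $\Gamma=(\Gamma_Q)$ of states, all but finitely many equal to the vacuum, such that the electrons of $\Gamma_Q$ lie in $Q_\delta$. We sample from it by drawing one wave function from each $\Gamma_Q$ independently and taking the wedge product. We write $\En(\Gamma)$ for the mean energy of the sample, $\rho_Q$ for the density of $\Gamma_Q$, and $\rho_\Gamma=\sum\rho_Q$.

From now on, $\|\cdot\|$ and $(\cdot,\cdot)$ without a subscript refer to $a=\delta$. Define
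\[
\Hloc=T-\sum_iv_\delta(x^i)+\sum_{i<j}\frac1{|x^i-x^j|},\qquad
e(\Gamma_Q)=\ang\Hloc_{\Gamma_Q}-\frac12\|\rho_Q\|^2,\qquad
e_0=\frac\omega{2\delta}\sum_\ell(Z^\ell)^2 .
\]
Electrons in different cells are at distance at least $2\delta$, where $w_\delta$ is the Coulomb kernel. Thus
\begin{equation}\label{eq:product}
\En(\Gamma)=\sum_Qe(\Gamma_Q)+\frac12\|\rho_\Gamma-\nu\|^2-e_0 .
\end{equation}
The repulsion in $\Hloc$ equals $Y_\delta+\frac12\|X\|^2-\omega n/(2\delta)$. Cutting $Q$ into $P$ pieces of diameter $\delta/C$ shows that $n^2\le P(n+Y_\delta)$. By \eqref{eq:hardy} and Jensen's inequality,
\begin{equation}\label{eq:coercive}
\Hloc\ge-Cn,\qquad
e(\Gamma_Q)\ge\Bigl\langle\frac12T+P^{-1}n^2-Pn\Bigr\rangle_{\Gamma_Q}.
\end{equation}

\begin{proposition}[Decoupling]\label{prop:decouple}
For every tiling there is a product state $\Gamma$ with $|\rho_\Gamma|_1=N$, whose electrons lie in the sets $Q_{4\delta}$, such that $\En(\Gamma)\le PN$ and
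\[
\E_{\mathcal T}\,\En(\Gamma)\le E+C\delta N .
\]
\end{proposition}

\begin{proof}
Fix a normalized, compactly supported $N$-electron wave function $\Psi$ with $\En(\Psi)\le E+\delta N$. Let $X$ be its configuration and $\rho$ its density. By Lemma~\ref{lem:stability} and convexity of $\Pi$,
\begin{equation}\label{eq:apriori}
\bigl\langle T+Y_d+\Pi(X)+\|X-\nu\|_d^2\bigr\rangle_\Psi+\Pi(\rho)\le CN .
\end{equation}
In this proof, $\E$ denotes expectation at fixed tiling.

\medskip\noindent{\bfseries Step 1: construction.}
Put $\chi_Q=(\phi_\delta*\one_Q)^{1/2}$. By Cauchy--Schwarz, $|\nabla\chi_Q|^2\le|\nabla\sqrt{\phi_\delta}|^2*\one_Q$. So $\sum_Q|\nabla\chi_Q|^2$ is at most $C\delta^{-2}$, and it vanishes at distance more than $\delta$ from the faces.

Let $\Phi_Q$ be the homothety of ratio $1-\kappa$ about the incentre of $Q$, where $\kappa$ is $5\delta$ divided by the inradius. Then $\kappa\le C\delta/\lambda$. The map $\Phi_Q$ sends the support of $\chi_Q$ into $Q_{4\delta}$ and moves its points by at most $C\delta\le1$. We define $\Gamma_Q$ as the localization of $\Psi$ by $\chi_Q$, transported unitarily by $\Phi_Q$.

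Its configuration has the following description. Add independent displacements of law $\phi_\delta$ to the points of $X$, and call the result $\widetilde X$. Let $X_Q$ consist of the points of $X$ whose displaced position lies in $Q$. Then $X_Q'=\Phi_Q(X_Q)$ has the law of the configuration of $\Gamma_Q$. Note that $\widetilde X$ does not depend on the tiling. We compare energies term by term in \eqref{eq:split} with $a=d$. The mean of the last term is unchanged.

\medskip\noindent{\bfseries Step 2: short-range terms.}
By \eqref{eq:IMS}, the kinetic energy averaged over tilings is at most
\[
(1-\kappa)^{-2}\bigl(\ang T_\Psi+CN/(\delta\lambda)\bigr)\le\ang T_\Psi+C\delta N .
\]
By \eqref{eq:ua}, $v_d(\Phi_Qx)\ge v_d(x)-C\delta v^*(x)$ on the support of $\chi_Q$. By \eqref{eq:hardy}, the attraction term increases by at most $C\delta N$.

For two electrons in the same cell, \eqref{eq:ua} and $1/r\le u_d(r)+C$ give
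\[
u_d((1-\kappa)r)\le u_d(r)+C\kappa\bigl(u_d(r)+\one_{r\le2}\bigr).
\]
Such pairs contribute at most $\ang{Y_d}_\Psi+C\delta N$. Pairs in different cells contribute
\[
\frac12\sum_{Q\ne Q'}\iint u_d(\Phi_Qx-\Phi_{Q'}x')\,\chi_Q^2(x)\chi_{Q'}^2(x')\rho(x)\rho(x')\dd x\dd x' .
\]
Here the kernel is at most $1/\delta$. It vanishes unless $|x-x'|\le3$ and $x$ is within distance $2$ of a face. The average of this term over tilings is at most $C\Pi(\rho)/(\delta\lambda)\le C\delta N$.

\medskip\noindent{\bfseries Step 3: the field term.}
For a family $W=(W_Q)$ of random measures, define
\[
\mathcal M(W)^2=\Bigl\|\sum_Q\E W_Q-\nu\Bigr\|_d^2+\sum_Q\E\|W_Q-\E W_Q\|_d^2 .
\]
By independence of the cells, the field term of $\Gamma$ has mean $\frac12\mathcal M((X_Q'))^2$. Since $\sum_Q\Pi(X_Q)\le\Pi(X)$, Lemma~\ref{lem:transport}(a) gives
\[
\E\|\widetilde X-X\|_d^2+\E\Bigl\|\sum_QX_Q'-\widetilde X\Bigr\|_d^2+\sum_Q\E\|X_Q'-\one_Q\widetilde X\|_d^2\le C\delta^2N .
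\]
In particular $\mathcal M((X_Q'))\le\mathcal M((\one_Q\widetilde X))+C\delta\sqrt N$. We apply Lemma~\ref{lem:GS} to $\sigma=\widetilde X-\E\widetilde X$, for which $\E\,\Pi(\sigma)\le CN$. This yields
\[
\E_{\mathcal T}\,\mathcal M((\one_Q\widetilde X))^2\le\E\|\widetilde X-\nu\|_d^2+CN/\lambda .
\]
Combining these bounds with \eqref{eq:apriori}, we obtain
\[
\E_{\mathcal T}\,\mathcal M((X_Q'))^2\le\E\|X-\nu\|_d^2+C\delta N .
\]
This proves the averaged estimate.

For an individual tiling, the terms of Step 2 are at most $PN$. The first term of $\mathcal M((X'_Q))^2$ is at most $CN$, and the second is at most $C\sum_Q\E|X_Q|_1^2\le C\lambda^3\E\,\Pi(X)$. Hence $\En(\Gamma)\le PN$.
\end{proof}

\subsection{Crowded cells and remote cells}

For a product state $\Gamma$ and a finite measure $m\ge0$, called the \emph{classical charge}, we set
\[
\mathcal R(\Gamma,m)=\sum_Qe(\Gamma_Q)+\frac12\|\rho_\Gamma+m-\nu\|^2-e_0 .
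\]
If $\mathcal R(\Gamma,m)\le PN$ and $|\rho_\Gamma|_1\le N$, then \eqref{eq:coercive} implies
\begin{equation}\label{eq:Rbound}
\sum_Q\ang{T+n^2}_{\Gamma_Q}+\|\rho_\Gamma+m-\nu\|^2\le PN .
\end{equation}

We use the classical balayage theorem \cite[Chapter IV]{Landkof} in the following form. Let $\Omega\subset\R^3$ be a finite union of closed balls, and let $\mu\ge0$ be a finite measure on its complement. There is a measure $\mu'\ge0$ on $\partial\Omega$ with $|\mu'|_1\le|\mu|_1$ and $\mu'*|\cdot|^{-1}\le\mu*|\cdot|^{-1}$, with equality of the potentials in the interior of $\Omega$.

\begin{proposition}[Truncation]\label{prop:truncate}
Let $\Gamma$ be given by Proposition~\ref{prop:decouple}. There is a pair $(\Gamma',m)$ with $|\rho_{\Gamma'}+m|_1\le N$ and
\[
\mathcal R(\Gamma',m)\le\En(\Gamma)+C\delta N+P\eta N,
\]
which has the following properties.
\begin{enumerate}
\item Each $\Gamma_Q'$ has at most $M$ electrons, all in $Q_{4\delta}$. It is the vacuum unless $Q\subset\{\dn\le M\}$.
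\item The measure $m$ is supported in $\{\dn\le\delta\}$, with $|m|_1\le P\eta N$ and $m(Q)\le P$ for every cell.
\end{enumerate}
\end{proposition}

\begin{proof}
We start from $(\Gamma,0)$ and modify the pair in four steps. Suppose that $\Gamma_Q=\Gamma^a+\Gamma^b$ is split according to the electron number, with densities $\rho^a,\rho^b$. To \emph{convert} $\Gamma^b$ means to replace it by the vacuum with the same weight and to add $\rho^b$ to $m$. This leaves $\rho_\Gamma+m$ unchanged. By \eqref{eq:coercive}, applied to $\Gamma^b$ completed by the vacuum, it changes $\mathcal R$ by
\begin{equation}\label{eq:convert}
-e(\Gamma^b)+(\rho^a,\rho^b)\le P\bigl(1+|\rho^a|_1\bigr)|\rho^b|_1 .
\end{equation}

\medskip\noindent{\bfseries Step 1: crowded cells.}
If $\ang n_{\Gamma_Q}>1/\eta$, convert all of $\Gamma_Q$. Otherwise convert the part with more than $\eta^{-2}$ electrons. In both cases $(1+|\rho^a|_1)|\rho^b|_1\le2\eta\ang{n^2}_{\Gamma_Q}$. By \eqref{eq:Rbound} and \eqref{eq:convert}, both $\mathcal R$ and $|m|_1$ increase by at most $P\eta N$.

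\medskip\noindent{\bfseries Step 2: sweeping remote electrons.}
Let $s=\lambda/\eta$, which exceeds the diameter of a cell. Among the numbers $r=10sj$ with $1\le j\le1/\eta$, choose one such that the shell $\{r\le\dn<r+10s\}$ carries mean electron number at most $\eta N$. Convert all cells contained in this shell. This again costs at most $P\eta N$.

Every other cell is either \emph{inner}, meaning contained in $\{\dn\le r+s\}$, or \emph{remote}, meaning contained in $\{\dn>r+9s\}$. Let $\mu$ be the total density of the remote cells. Let $\beta\ge0$ be the sum of $m$ and of the densities of the inner cells.

On remote cells $v_\delta=0$. We drop their kinetic energy, bound the Coulomb kernel below by $w_s$, and use Jensen's inequality. This gives
\[
\sum_{Q\text{ remote}}e(\Gamma_Q)+\frac12\|\mu\|^2
\ge\frac12\|\mu\|_s^2-\frac{\omega N}{2s}\ge\frac12\|\phi_s*\mu\|^2-C\eta N .
\]
The function $w_\delta*(\beta-\nu)$ is superharmonic on $\{\dn>\delta\}$, so $(\mu,\beta-\nu)\ge(\phi_s*\mu,\beta-\nu)$. Emptying the remote cells and adding the classical charge $\phi_s*\mu$ therefore increases $\mathcal R$ by at most $C\eta N$.

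Let $\mu'$ be the balayage of $\mu$ onto $\{\dn\le r+9s\}$, and put $\zeta=\phi_s*\mu'$. For every positive measure $\beta'$ we have $(\zeta,\beta')\le(\phi_s*\mu,\beta')$, with equality for $\beta'=\nu$. Applying this twice gives $\|\zeta\|^2\le\|\phi_s*\mu\|^2$. Replacing $\phi_s*\mu$ by $\zeta$ thus increases neither $\mathcal R$ nor the total charge. The function $\zeta$ is supported in $\{r+8s\le\dn\le r+10s\}$.

\medskip\noindent{\bfseries Step 3: turning the swept charge back into electrons.}
Let $\sigma=\beta+\zeta-\nu$, so that $\|\sigma\|^2\le PN$ by \eqref{eq:Rbound}. The kernel $k=\phi_{4s}*\phi_\delta$ satisfies $\phi_s\le Ck*\phi_s$. On the support of $\zeta$ we have $k*\nu=0$, and hence $\zeta\le Ck*\zeta\le Ck*\sigma$ there. Since $|\xi|\,|\widehat{\phi_{4s}}(\xi)|\le C/s$, Plancherel's theorem gives $\|\zeta\|_{L^2}^2\le Cs^{-2}\|\sigma\|^2$. The numbers $z_Q=\int_Q\zeta$ therefore satisfy
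\[
\sum_Qz_Q^2\le P\eta^2N .
\]
In cells with $z_Q>1$, we leave $\one_Q\zeta$ as classical charge. Its total mass is at most $\sum z_Q^2$.

The cells with $0<z_Q\le1$ are not inner, so they currently carry the vacuum. In each of them we remove $\one_Q\zeta$. Instead we place, with probability $z_Q$, one electron in an orbital supported in $Q_{4\delta}$ with kinetic energy at most $C\lambda^{-2}$. The new terms $e(\Gamma_Q)$ sum to at most $CN\lambda^{-2}$. By Lemma~\ref{lem:transport}(b), $\sigma$ changes by at most $P\eta\sqrt N$ in norm. So $\mathcal R$ increases by at most $C\delta N+P\eta N$. This defines $\Gamma'$. Property 1 holds because $r+11s\le M$, and at this point $|m|_1\le P\eta N$.

\medskip\noindent{\bfseries Step 4: relaxing the classical charge.}
Replace $m$ by a minimizer of $\|\rho_{\Gamma'}+m'-\nu\|$ over all $m'\ge0$ with $|m'|_1\le|m|_1$. It exists by vague compactness and lower semicontinuity of the norm. Consider the smooth potential $\Xi=w_\delta*(\rho_{\Gamma'}+m-\nu)$. Moving a small part of $m$ to an arbitrary point shows that $\Xi$ attains its global minimum at every point of $\operatorname{supp}m$. There $\Delta\Xi\ge0$, and so
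\[
\phi_\delta*\phi_\delta*m\le\phi_\delta*\phi_\delta*\nu\le C\delta^{-3}\one_{\dn\le\delta}
\qquad\text{on }\operatorname{supp}m .
\]
Now $\phi_\delta*\phi_\delta\ge\delta^{-3}/C$ on $B(0,\delta/2)$. Every $x\in\operatorname{supp}m$ therefore satisfies $\dn(x)\le\delta$ and $m(B(x,\delta/2))\le C$. A covering argument gives property 2.
\end{proof}

\subsection{A finite density functional}

A cell is \emph{active} if its incentre lies in $\{\dn\le M\}$. There are at most $CM^3N$ active cells. Let $G$ be the set of points of $h\Z^3$ in active cells, so that $\#G\le P_*N$. Our discrete densities are the elements of
\[
\mathcal Q=\bigl(h^4\Z\cap[0,2M]\bigr)^G .
\]
We identify $q\in\mathcal Q$ with the measure $\sum_yq_y\dirac_y$ and write $q_Q=\one_Qq$. For a measure $\sigma$ on the active cells, $[\sigma]$ is obtained by moving mass to the nearest grid point in the same cell. The distance moved is at most $Ch$.

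Let $\mathcal V_Q$ be spanned by the hat functions supported in $Q_{3\delta}$. Let $\mathcal K_Q$ be the set of states on $\bigoplus_{n\le M}\bigwedge^n\mathcal V_Q$, a space of dimension at most $K$. With $\theta(t)=t+t^2$, we define
\[
F_Q(\Gamma_Q,q)=\ang\Hloc_{\Gamma_Q}+A\,\theta\bigl(|q_Q-[\rho_Q]|_1\bigr)-\frac12\|q_Q\|^2,
\qquad F_Q(q)=\min_{\Gamma_Q\in\mathcal K_Q}F_Q(\Gamma_Q,q),
\]
and
\begin{equation}\label{eq:F}
\F(q)=\sum_{Q\text{ active}}F_Q(q)+\frac12\|q-\nu\|^2-e_0+\Lambda^{-4}\bigl(|q|_1-N\bigr)_+^2 .
\end{equation}
The term $F_Q(q)$ depends only on $q_Q$. Testing with the vacuum and using \eqref{eq:coercive} gives $|F_Q(q)|\le P_*$.

\begin{proposition}[Upper bound on the minimum]\label{prop:upper}
We have $\E_{\mathcal T}\min_{\mathcal Q}\F\le E+C\delta N$.
\end{proposition}

\begin{proof}
Fix the tiling. Take $(\Gamma',m)$ from Proposition~\ref{prop:truncate}, with cell densities $\rho'_Q$, and set $q^0=[\rho_{\Gamma'}+m]$. Its entries are at most $M+P\le2M$. Round each entry independently to an adjacent multiple of $h^4$, preserving its mean. This gives a random $q\in\mathcal Q$ with $|q_Q-q_Q^0|_1\le Ph$.

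Apply Lemma~\ref{lem:FE} to each wave function in $\Gamma_Q'$ and assign the lost weight to the vacuum. We obtain $\Gamma_Q^h\in\mathcal K_Q$, with density $\rho^h_Q$. For the potential in $\Hloc$ one can take $\kappa=CM^2$. By \eqref{eq:Rbound},
\[
\sum_Q\bigl(\ang\Hloc_{\Gamma^h_Q}-\ang\Hloc_{\Gamma'_Q}\bigr)\le PM^3hN,
\qquad\sum_Q|\rho^h_Q-\rho_Q'|_1\le PM^2hN .
\]
Next, $|q_Q-[\rho^h_Q]|_1\le Ph+m(Q)+|\rho_Q^h-\rho_Q'|_1$. The last two terms are at most $P$ and $2M$ respectively. Hence
\[
\sum_Q\theta\bigl(|q_Q-[\rho^h_Q]|_1\bigr)\le P(\eta+M^4h)N .
\]
By Lemma~\ref{lem:transport}(b) and $\sum_Qm(Q)^2\le P\eta N$,
\[
\|q^0-\rho_{\Gamma'}-m\|^2+\sum_Q\|q_Q^0-\rho_Q'\|^2\le P(\eta+h^2)N .
\]
The rounding adds the same variance to $\|q-\nu\|^2$ and to $\sum_Q\|q_Q\|^2$, and these contributions cancel in $\F$. Since $|q^0|_1\le N$, the last term of \eqref{eq:F} has mean at most $h^8\#G\le PM^3hN$. By Cauchy--Schwarz and \eqref{eq:Rbound}, the mean of $\F(q)$ over the rounding is at most
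\[
\mathcal R(\Gamma',m)+PA\bigl(\eta^{1/2}+M^4h\bigr)N .
\]
The last term is at most $\delta N$ once $c_2$ and then $c_3$ are large. Propositions~\ref{prop:decouple} and~\ref{prop:truncate} complete the proof.
\end{proof}

The following lemma combines convex optimization in bounded dimension with a tree code. Its proof is in the appendix.

\begin{lemma}[Implementation]\label{lem:implement}
Fix an accuracy equal to any fixed power of $\delta$. After a preprocessing of cost $KN\log^c(ND)$, each of the following tasks costs at most $K\log^c(ND)$:
\begin{enumerate}
\item computing $F_Q(q)$ to this accuracy, and a finite mixture in $\mathcal K_Q$ that attains it to this accuracy;
\item changing one entry of a stored density $q$;
\item evaluating $w_\delta*(q-\nu)$ to this accuracy at a grid point or a nucleus.
\end{enumerate}
\end{lemma}

\subsection{From densities to wave functions}

\begin{proposition}[Realization]\label{prop:realize}
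Let $N\ge N_0$, fix the tiling, and let $q\in\mathcal Q$ satisfy $\F(q)\le E+N$. At cost $KN\log^c(ND)$ one can sample an NJS function $\Phi$ of size at most $KN$, with a random number $n$ of electrons, such that
\[
\mathbb P(n>N)\le\frac1{10},\qquad
\E\bigl(\En(\Phi)-E\bigr)_+\le\F(q)-E+C\delta N .
\]
In particular, $\min_{\mathcal Q}\F\ge E-C\delta N$ for every tiling.
\end{proposition}

\begin{proof}
{\bfseries Step 1: local states.}
By Lemma~\ref{lem:implement}, we compute in each active cell a mixture that attains $F_Q(q)$ up to $h/2$. Its normalized members have $H^1$ norm at most $P_*$. Replace each of them by the normalization of the NJS function from Lemma~\ref{lem:network}, with $\gamma$ a sufficiently high power of $\delta$. We obtain states $\Gamma_Q$ with
\[
F_Q(\Gamma_Q,q)\le F_Q(q)+h .
\]
They are mixtures of the vacuum and of NJS functions of size at most $K$, with at most $M$ electrons, all in $Q_{3\delta}$. The errors $h$ sum to at most $CM^3hN\le\delta N$.

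Put $n_Q=|\rho_Q|_1$ and $\mu_Q=|q_Q-[\rho_Q]|_1$. We have $\|\rho_Q\|\le Pn_Q$ and $\|q_Q-\rho_Q\|\le P(\mu_Q+hn_Q)$. By \eqref{eq:coercive},
\[
F_Q(\Gamma_Q,q)\ge P^{-1}n_Q^2-Pn_Q+A\theta(\mu_Q)-P(\mu_Q+hn_Q)(\mu_Q+n_Q).
\]
We use $n_Q\le|q_Q|_1+\mu_Q$ in the linear term, and Young's inequality in the last one. For $c_1$ and $c_3$ large this gives
\[
F_Q(\Gamma_Q,q)\ge P^{-1}n_Q^2+\frac A2\theta(\mu_Q)-P|q_Q|_1 .
\]
Since $\Lambda^4\le N$, the sum of the terms $P|q_Q|_1$ is at most $PN+\frac12\Lambda^{-4}(|q|_1-N)_+^2$. The assumption $\F(q)\le CN$ therefore implies
\begin{equation}\label{eq:qbound}
\sum_Qn_Q^2+A\sum_Q\theta(\mu_Q)+\|q-\nu\|^2+\Lambda^{-4}(|q|_1-N)_+^2\le PN .
\end{equation}

\medskip\noindent{\bfseries Step 2: matching the charge of every cell.}
We modify $\Gamma_Q$ into a state $\widetilde\Gamma_Q$ whose mean electron number is exactly $|q_Q|_1$.

If $n_Q>|q_Q|_1$, replace $\Gamma_Q$ by the vacuum with probability $1-|q_Q|_1/n_Q$. Since $\Hloc\ge-Cn$, this increases $\ang\Hloc$ by at most $C\mu_Q$.

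Otherwise let $t=|q_Q|_1-n_Q\le\mu_Q$. Independently of $\Gamma_Q$, draw $k\in\{\lfloor t\rfloor,\lceil t\rceil\}$ with mean $t$, so that $\E k^2\le\theta(\mu_Q)$. Fix a cube of side $\delta/4$ in $Q_\delta\setminus Q_{2\delta}$. In it we place $k$ additional electrons, in hat functions with disjoint supports and width $\delta k^{-1/3}/C$. Their kinetic energy is at most $Pk^{5/3}$. Their density is at most $Pk$, so their mutual repulsion is at most $Pk^2$. They lie at distance at least $\delta$ from the other electrons.

In both cases,
\[
\ang\Hloc_{\widetilde\Gamma_Q}\le\ang\Hloc_{\Gamma_Q}+P\bigl(\theta(\mu_Q)+\mu_Qn_Q\bigr),
\qquad|\widetilde\rho_Q-\rho_Q|_1\le\mu_Q .
\]
The measure $\widetilde\rho_Q-q_Q$ has mass zero and transport cost at most $P(\mu_Q+hn_Q)$. Lemma~\ref{lem:transport}(b) and \eqref{eq:qbound} give
\[
\|\rho_{\widetilde\Gamma}-q\|^2+\sum_Q\|\widetilde\rho_Q-q_Q\|^2\le P(A^{-1}+h^2)N .
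\]
We now compare \eqref{eq:product} with \eqref{eq:F}, using \eqref{eq:qbound} and Cauchy--Schwarz. For $c_1$ and $c_3$ large,
\[
\En(\widetilde\Gamma)\le\F(q)+\delta N+P(A^{-1/2}+h)N\le\F(q)+2\delta N .
\]

\medskip\noindent{\bfseries Step 3: the total electron number.}
Replace each $\widetilde\Gamma_Q$ by the vacuum with probability $p=N^{-2/5}$. Let $\Phi$ be a sample of the resulting product state. By Lemma~\ref{lem:glue}(a), it is an NJS function of size at most $KN$.

This thinning increases $e(\widetilde\Gamma_Q)$ by at most $p(C|\widetilde\rho_Q|_1+\|\widetilde\rho_Q\|^2)$, and these amounts sum to at most $pPN$. We have $\|\rho_{\widetilde\Gamma}-\nu\|\le PN^{1/2}$ and $\frac12\|\nu\|^2=U+e_0$. Hence $\|\rho_{\widetilde\Gamma}\|\le PN^{5/6}$ by Lemma~\ref{lem:stability}. The field term thus increases by at most $P(pN^{4/3}+p^2N^{5/3})\le PN^{14/15}$. For $c_5$ large,
\begin{equation}\label{eq:meanPhi}
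\E\,\En(\Phi)\le\F(q)+3\delta N .
\end{equation}

By \eqref{eq:qbound}, $|q|_1\le N+P\Lambda^2\sqrt N$. For $c_5$ large it follows that $\E n=(1-p)|q|_1\le N-\frac12N^{3/5}$. The number $n$ is a sum of at most $P_*N$ independent terms, each bounded by $P_*$. By Chebyshev's inequality,
\[
\mathbb P(n>N)\le P_*N^{-1/5}\le\frac1{10}.
\]
When $n\le N$ we have $\En(\Phi)\ge E$ by Lemma~\ref{lem:glue}(b). In all cases $\En(\Phi)-E\ge-C(N+n)\ge-P_*N$ by Lemma~\ref{lem:stability}. So $\E(\En(\Phi)-E)_-\le P_*N^{4/5}\le\delta N$. Together with \eqref{eq:meanPhi}, this proves the energy estimate.

For the last assertion, apply this estimate to a minimizer of $\F$. If the minimum exceeds $E+N$, there is nothing to prove.
\end{proof}

\subsection{Local minima are almost global}

For $y\in G$, let $\mathcal N_y(q)$ be the set of densities in $\mathcal Q$ that agree with $q$ outside $B(y,2\Lambda)$. It has at most $K$ elements. The gain available at $y$ is
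\[
\mathcal G_y(q)=\F(q)-\min_{\mathcal N_y(q)}\F\ \ge0 .
\]

\begin{proposition}[Local-to-global inequality]\label{prop:local}
For every tiling $\mathcal T$ and every $q\in\mathcal Q$,
\[
\F(q)-\min_{\mathcal Q}\F\le\sum_{y\in G}\mathcal G_y(q)+\delta N .
\]
\end{proposition}

\begin{proof}
Let $q^*$ be a minimizer and let $\sigma=q^*-q$. Draw a second random tiling $\mathcal T'$, of scale $\Lambda$. In each tile $\triangle\in\mathcal T'$ that meets $G$, choose a point $y_\triangle\in G$. These points are distinct, and $q+\one_\triangle\sigma\in\mathcal N_{y_\triangle}(q)$. Hence
\begin{equation}\label{eq:swap}
-\sum_{y\in G}\mathcal G_y(q)\le\E_{\mathcal T'}\sum_\triangle\bigl(\F(q+\one_\triangle\sigma)-\F(q)\bigr).
\end{equation}
We estimate the right-hand side for each of the three non-constant parts of $\F$.

A cell $Q$ contained in one tile contributes exactly $F_Q(q^*)-F_Q(q)$. The probability that $Q$ is cut is at most $C\lambda/\Lambda$. In that event it meets at most $C$ tiles, and $|F_Q|\le P_*$. The local terms therefore contribute at most
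\[
\sum_Q\bigl(F_Q(q^*)-F_Q(q)\bigr)+P_*N/\Lambda .
\]

Since $\Pi(\sigma)\le P_*N$, Lemma~\ref{lem:GS} bounds the contribution of the field term:
\[
(q-\nu,\sigma)+\frac12\E_{\mathcal T'}\sum_\triangle\|\one_\triangle\sigma\|^2
\le\frac12\|q^*-\nu\|^2-\frac12\|q-\nu\|^2+P_*N/\Lambda .
\]

Finally, the function $\varpi(t)=\Lambda^{-4}(t-N)_+^2$ is convex, with $\varpi''\le2\Lambda^{-4}$. We have $|\sigma(\triangle)|\le P_*\Lambda^3$ and $|\sigma|_1\le P_*N$. The penalty therefore contributes at most
\[
\varpi'(|q|_1)\,\sigma(\R^3)+\Lambda^{-4}\E_{\mathcal T'}\sum_\triangle\sigma(\triangle)^2
\le\varpi(|q^*|_1)-\varpi(|q|_1)+P_*N/\Lambda .
\]

Altogether, the right-hand side of \eqref{eq:swap} is at most $\F(q^*)-\F(q)+P_*N/\Lambda$. It remains to take $c_4$ large.
\end{proof}

\subsection{The descent algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to reach the error $C\delta N$, since we can then take $\delta$ of order $\eps/C$. If $N<N_0$, we use Proposition~\ref{prop:small}. For $N\ge N_0$ the algorithm is as follows.
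\begin{enumerate}
\item Draw the tiling $\mathcal T$ and set $q=0$.
\item Repeat the following step $k$ times. Draw $y\in G$ uniformly, and replace $q$ by an element of $\mathcal N_y(q)$ that minimizes $\F$ on this set up to $\delta N/\#G$.
\item Compute $\widetilde E=\F(q)$ up to $\delta N$.
\item Sample $\Phi$ by the procedure of Proposition~\ref{prop:realize}. If it has at most $N$ electrons, pad it as in Lemma~\ref{lem:glue}(b) and return the result $\Psi$.
\end{enumerate}

\medskip\noindent{\bfseries Accuracy.}
Fix $\mathcal T$, and let $a_j$ be the mean of $\F(q)-\min\F$ after $j$ steps. Then $a_0\le P_*N^2$. Proposition~\ref{prop:local} gives
\[
a_{j+1}\le\Bigl(1-\frac1{\#G}\Bigr)a_j+\frac{2\delta N}{\#G}.
\]
Thus $a_k\le3\delta N$ for a choice $k=\lceil P_*N\log N\rceil$. Averaging over $\mathcal T$ and using Proposition~\ref{prop:upper}, we find that the final density satisfies $\E\,\F(q)\le E+C\delta N$.

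By Proposition~\ref{prop:realize}, $\F(q)\ge E-C\delta N$ always holds. Markov's inequality now shows that $|\F(q)-E|\le C\delta N\le N$ with probability at least $9/10$. Condition on this event. By Proposition~\ref{prop:realize} and Markov's inequality again, with probability at least $8/10$ we have both $n\le N$ and $\En(\Phi)\le E+C\delta N$. Padding adds at most $C\delta N$. The algorithm therefore succeeds with probability at least $0.72$, and $\Psi$ has size at most $KN$. This also proves the existence statement.

\medskip\noindent{\bfseries Cost.}
A descent step examines at most $K$ candidates $q'$. The difference $\F(q')-\F(q)$ involves the terms $F_Q$ of the cells that meet $B(y,2\Lambda)$, the stored number $|q|_1$, and
\[
(q'-q,q-\nu)+\frac12\|q'-q\|^2 .
\]
Its only other non-local input is thus the potential $w_\delta*(q-\nu)$ at the grid points of the ball. The required accuracy is a power of $\delta$. By Lemma~\ref{lem:implement}, one step costs at most $K\log^c(ND)$. The final value of $\F$ needs at most $P_*N$ evaluations of local terms and potentials. The total cost is therefore at most $KN\log^c(ND)$.
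\end{proof}

\section{Conclusion}

At any fixed accuracy per electron, the molecular ground-state energy problem does not suffer from the curse of dimensionality. One determinant and a product of local neural Jastrow factors suffice, and a classical algorithm finds them at almost linear cost. At this accuracy, quantum correlations need only be kept within cells of bounded size. Different cells communicate through the mean electrostatic potential and the total charge. The positivity of the Coulomb interaction, in the form of Lemma~\ref{lem:GS}, is used twice: it justifies this decoupling, and it excludes bad local minima of the resulting functional.

We have not tried to optimize the exponent in $K=\exp(C\eps^{-c})$, and we do not know its best value. It also remains open whether a spectral gap permits a better dependence on $\eps$, and whether gradient-based training of \eqref{eq:ansatz} enjoys a guarantee comparable to Proposition~\ref{prop:local}.

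\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:GS}}

\begin{proof}
Let $\triangle$ be a tetrahedron, and let $l_0,\dots,l_3$ be the linear parts of its barycentric coordinates. The set $\triangle\cap(\triangle+z)$ consists of the points whose $j$-th barycentric coordinate is at least $l_j(z)_+$ for every $j$. Its volume is $|\triangle|\,(1-\sum_jl_j(z)_+)_+^3$. After averaging over translations and rotations, two points with difference $z$ lie in the same cell with probability
\[
k(z)=\E\,(1-\alpha|z|/\lambda)_+^3 .
\]
Here $\alpha$ is a bounded positive random variable whose law does not depend on $z$.

Consider the continuous function $g_0(z)=(1-(1-|z|)_+^3)/|z|$. It equals $3-3|z|+|z|^2$ in the unit ball and $1/|z|$ outside, and it is $C^1$ across the sphere. Hence $-\Delta g_0=6(1-|z|)_+/|z|$, and the radial Fourier formula gives
\[
\widehat{g_0}(\xi)=24\pi\,\frac{|\xi|-\sin|\xi|}{|\xi|^5}\ge0 .
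\]
The function $g_1(z)=(1-k(z))/|z|=\E[(\alpha/\lambda)g_0(\alpha z/\lambda)]$ is therefore positive definite, with $0\le g_1\le C/\lambda$.

The difference $\|\sigma\|_a^2-\E_{\mathcal T}\sum_Q\|\one_Q\sigma\|_a^2$ is the quadratic form in $\sigma$ with kernel
\[
(1-k(z))w_a(z)=g_1(z)-g_1(z)\bigl(1-|z|w_a(z)\bigr).
\]
The first term contributes a non-negative amount. By \eqref{eq:ua}, the second is bounded in absolute value by $C\lambda^{-1}\one_{|z|\le1}$. It contributes at least $-C\Pi(\sigma)/\lambda$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:implement}}

\begin{proof}
We locate each nucleus in the tiling and in the grid by binary search, list the nearby cells and grid points, and remove duplicates by sorting. We store the grid points and nuclei in a tree of dyadic cubes whose leaves have side one. Empty cubes are omitted. The depth is $O(\log(D+M))$.

\medskip\noindent{\bfseries Local terms.}
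On $Q$, the operator $\Hloc$ involves only the nuclei within distance $\delta$ of $Q$. The Gram matrix of the hat functions is explicit and has condition number at most $27$. We orthonormalize them and pass to the associated Slater basis, which has at most $K$ elements. In this basis, the matrices of $\Hloc$ and of $\Gamma_Q\mapsto[\rho_Q]$ are linear combinations of one- and two-electron integrals. The integrands are explicit, with at worst Coulomb singularities. Riemann sums give these integrals, and the values of $w_\delta$, to any accuracy $1/K$ at a cost polynomial in $K$.

The map $\Gamma_Q\mapsto F_Q(\Gamma_Q,q)$ is convex, with Lipschitz constant at most $K$. Its domain is the set of block-diagonal density matrices of order at most $K$. Within its affine span, this set has bounded diameter and contains a ball of radius $1/K$. The ellipsoid method \cite{GLS} minimizes such a function at a cost polynomial in the dimension and in the logarithms of these bounds and of the inverse accuracy. A Cholesky factorization of each block writes the result as a finite mixture.

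\medskip\noindent{\bfseries Potentials.}
We use a tree code \cite{BarnesHut,GreengardRokhlin}. Each cube of the tree stores the moments of $q-\nu$ on that cube, about its centre, up to degree $p=\lceil C\log(N/\delta)\rceil$. Changing one entry of $q$ affects one cube per level.

To evaluate the potential at $x$, start from the root. Subdivide every cube whose side exceeds one and whose distance to $x$ is less than ten times its side. This produces a bounded number of cubes per level. The unit cubes within distance ten of $x$ contain at most $P_*$ charges, which we sum directly. On each of the other cubes, $w_\delta(x-\cdot)$ is the Coulomb kernel, and its Taylor polynomial of degree $p$ has error at most $2^{-p}$. The stored moments thus give the potential up to $2^{-p}|q-\nu|_1\le2^{-p}P_*N$, which is below the prescribed accuracy. Updates and evaluations cost at most $K$ times a polynomial in $p$ and in the depth of the tree.
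\end{proof}

\end{document}
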